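\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mf}{\mathfrak}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}

\title[Mordell--Weil groups over split prime $\Z_p$-extensions]
{On the Mordell--Weil groups of elliptic curves without complex multiplication over split prime $\Z_p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field, let $p$ be a prime which splits in $K$, say $p\OK=\p\p^*$, and let $K_\infty$ be the $\Z_p$-extension of $K$ unramified outside $\p$. Let $F/K$ be a finite abelian extension, and let $E/\Q$ be an elliptic curve without complex multiplication whose conductor is prime to $p$ and to the discriminant of $F$. We prove that $E(FK_\infty)$ is finitely generated. The prime $p=2$ is allowed, the reduction at $p$ may be ordinary or supersingular, and nothing is assumed about the rank of $E$. Several split prime towers may be taken at once. We deduce this from a non-vanishing theorem, valid for every modular elliptic curve over $K$ without complex multiplication, for twists by characters whose conductor is far from being stable under complex conjugation.
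\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field with ring of integers $\OK$, discriminant $D$ and class number $h$. Mazur's growth number conjecture \cite[\S 18]{Ma} predicts that an elliptic curve over $\Q$ with good ordinary reduction at $p$ has bounded rank in every $\Z_p$-extension of $K$ other than the anticyclotomic one. For the cyclotomic extension this follows from the theorems of Rohrlich \cite{Ro} and Kato \cite{Ka}. When $p\OK=\p\p^*$ splits, the next extension to consider is the split prime $\Z_p$-extension $K_\infty$, which is unramified outside $\p$.

For curves with complex multiplication by $K$, this tower is accessible through elliptic units. Kezuka \cite{Ke} proved its main conjecture over the Hilbert class field $H$ of $\Q(\sqrt{-q})$, with $q\equiv 7\bmod 8$ prime and $p\nmid h$, including the case $p=2$. One of the applications given there and in \cite{CKL} is the finite generation, modulo torsion, of the points of twists of the Gross curves over $HK_\infty$. For the main conjecture at $p=2$ over other imaginary quadratic fields, see M\"uller \cite{Mu}. For curves without complex multiplication, the results on the growth number conjecture in \cite{KL,GHKL} depend on hypotheses concerning the rank, $p$-adic heights or Iwasawa invariants. In this paper we treat the split prime tower for such curves with none of these hypotheses.

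Call an abelian extension $\KK/K$ \emph{one-sided} if only finitely many primes ramify in it, and there is no prime $\mf q$ of $K$ such that $\mf q$ and its complex conjugate $\mf q^*$ both have infinite inertia group. The field $FK_\infty$ is one-sided for every finite abelian extension $F/K$. So is the compositum of $F$ with split prime towers belonging to finitely many distinct rational primes.

\begin{ithm}[Theorem \ref{fg}]\label{A}
Let $\KK/K$ be one-sided. Let $E/\Q$ be an elliptic curve without complex multiplication which has good reduction at every prime ramified in $\KK/\Q$. Then $E(\KK)$ is finitely generated.
\end{ithm}

In particular, the Mordell--Weil form of the growth number conjecture holds for both split prime $\Z_p$-extensions of $K$ whenever the conductor of $E$ is prime to $pD$. Theorem \ref{A} rests on the following result, which has no coprimality hypothesis and applies to the whole maximal abelian extension of $K$ unramified outside a finite set.

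\begin{ithm}[Theorem \ref{nv}]\label{B}
Let $E/K$ be a modular elliptic curve of conductor $\mf n$ without complex multiplication, let $\Sigma$ be a finite set of rational primes, and let $\eta>0$. There is a constant $C$ with the following property. If $\chi$ is a Hecke character of $K$ of finite order and conductor $\mf f$, unramified outside $\Sigma$, and $L(E/K,\chi,1)=0$, then
\[
\N\mf f\leqslant C\left(\N\mf n\cdot \N(\mf f+\mf f^*)^7\right)^{1+\eta}.
\]
If $E$ has good reduction above $\Sigma$, then $C$ depends only on $K$, $\Sigma$ and $\eta$.
\end{ithm}

Every curve which descends to $\Q$ is modular, and a proof that all elliptic curves over $K$ are modular has been announced in \cite{OAI}. We do not use this announcement.

The method of proof of Theorem \ref{B} is Rohrlich's \cite{Ro}: one averages a rapidly convergent series for the central value over Galois conjugates of $\chi$. The closest earlier work is that of Kwon and Sun \cite{KS}, who applied this method over number fields to characters of $p$-power order whose conductor is a power of a single split prime. What is added here is that the characters may have any order and may ramify at any primes above $\Sigma$, that no prime is excluded, and that the bound is polynomial in $\N\mf n$ and in the conjugation-stable part of $\mf f$. The passage from $L$-values to points is the theorem of Bertolini, Darmon and Rotger \cite{BDR}.

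These results fall short of the two main problems in this setting. They say nothing about the vanishing of the $\mu$-invariant over non-abelian extensions of $K$, the analogue of Iwasawa's conjecture studied in \cite{CKL}. Nor do they settle the growth number conjecture for $\Z_p$-extensions ramified at both $\p$ and $\p^*$. In such an extension $\N(\mf f+\mf f^*)$ is comparable to $\N\mf f$, and Theorem \ref{B} is empty.

In Section \ref{s2} we collect the properties of the $L$-functions that we need. In Section \ref{s3} we choose a set of conjugates of $\chi$ which differ from it by characters ramified at no more than one prime above each rational prime, and we estimate the resulting averages. The two theorems are proved in Sections \ref{s4} and \ref{s5}.

\section{The Twisted $L$-functions}\label{s2}

Until the end of Section \ref{s4}, $E/K$ is a modular elliptic curve of conductor $\mf n$ without complex multiplication. Thus its Tate modules correspond, at every place, to a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2$ over $K$ of weight two and trivial central character. Given a Hecke character $\chi$ of finite order, write $\chi_v$ for its local components and
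\[
L(E/K,\chi,s)=\sum_{\mf a}a_\chi(\mf a)\N\mf a^{-s}
\]
for the primitive twisted $L$-function. We use the following standard facts.

\smallskip
\noindent (L1) Let $C_\chi$ be $D^2$ times the norm of the conductor of $\pi\otimes\chi$. Then
\[
\Lambda(\chi,s)=C_\chi^{s/2}(2\pi)^{-2s}\Gamma(s)^2L(E/K,\chi,s)
\]
is entire and bounded in vertical strips, and $\Lambda(\chi,s)=W(\chi)\Lambda(\overline\chi,2-s)$. Here $W(\chi)$ is the product of the local root numbers $\epsilon(\pi_v\otimes\chi_v)$, each of absolute value $1$ \cite[Theorem 11.1]{JL}. If $\chi$ has conductor $\mf f$, then $C_\chi\leqslant D^2\,\N\mf n\,\N\mf f^2$. Hasse's bound gives $|a_\chi(\mf a)|\leqslant d(\mf a)\N\mf a^{1/2}$, where $d(\mf a)$ is the number of ideals dividing $\mf a$.

\smallskip
\noindent (L2) Twisting a local representation by an unramified character $\mu$ does not change its conductor. It multiplies the root number by $\mu(\varpi_v)^b$, where $\varpi_v$ is a uniformiser and the integer $b$ is independent of $\mu$.

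\smallskip
\noindent (L3) Let $\p$ be a split prime, so that $K_\p=\Q_p$. If $\lambda$ is a character of $\Q_p^\times$ of finite order whose conductor $p^n$ is sufficiently large, then $\pi_\p\otimes\lambda$ has trivial Euler factor, conductor $p^{2n}$ and root number $\epsilon(\lambda)^2$ \cite[Proposition 3.8]{JL}. For the standard additive character this reads
\[
\epsilon(\pi_\p\otimes\lambda)=\lambda(p)^{2n}g(\lambda)^2,\qquad
g(\lambda)=p^{-n/2}\sum_{x\in(\Z/p^n\Z)^\times}\overline\lambda(x)e^{2\pi i x/p^n}.
\]
If $E$ has good reduction at $\p$, then $\pi_\p$ is an unramified principal series, and this holds for every $n\geqslant 1$.

\smallskip
\noindent (L4) If $L(E/K,\chi,1)=0$, then $L(E/K,\chi^t,1)=0$ for every integer $t$ prime to the order of $\chi$. This follows from the Galois equivariance of the normalised critical values \cite{Hi}, since the Hecke eigenvalues of $E$ are rational.

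\smallskip
For $y>0$, put
\[
V(y)=\frac{1}{2\pi i}\int_{\mathrm{Re}(s)=2}(2\pi)^{-2s}\Gamma(1+s)^2y^{-s}\frac{ds}{s}.
\]
Estimating the integral on this line and on the line $\mathrm{Re}(s)=-1/2$, we obtain
\begin{equation}\label{V}
V(y)=1+O(y^{1/2}),\qquad V(y)\ll (1+y)^{-2}.
\end{equation}

\begin{lem}\label{afe}
If $X,Y>0$ satisfy $XY=C_\chi$, then
\[
L(E/K,\chi,1)=\sum_{\mf a}\frac{a_\chi(\mf a)}{\N\mf a}V\Big(\frac{\N\mf a}{X}\Big)
+W(\chi)\sum_{\mf a}\frac{\overline{a_\chi(\mf a)}}{\N\mf a}V\Big(\frac{\N\mf a}{Y}\Big).
\]
\end{lem}

\begin{proof}
Integrate $\Lambda(\chi,1+s)(X/\sqrt{C_\chi})^s s^{-1}$ along $\mathrm{Re}(s)=2$, and move the contour to $\mathrm{Re}(s)=-2$. The residue at $s=0$ is $\Lambda(\chi,1)$. On the new line, replace $s$ by $-s$ and apply the functional equation. The lemma follows on expanding both Dirichlet series and dividing by $(2\pi)^{-2}\sqrt{C_\chi}$.
\end{proof}

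\section{Galois Averages}\label{s3}

\subsection{Construction of the Conjugates}

Fix $\Sigma$. Choose $n_0\geqslant 3$ so that (L3) holds for $n\geqslant n_0$ at every split prime above $\Sigma$. When $E$ has good reduction above $\Sigma$, we take $n_0=3$. From now on, implied constants depend only on $K$, $\Sigma$, $n_0$ and, where it appears, $\varepsilon$.

Let $\chi$ be a character of finite order and conductor $\mf f$, unramified outside $\Sigma$. Above each $p\in\Sigma$ which splits in $K$, choose one prime $\p$ with $\ord_\p\mf f\geqslant\ord_{\p^*}\mf f$, and put
\[
n_p=\ord_\p\mf f,\qquad e_p=\ord_{\p^*}\mf f.
\]
Let $T$ be the set of chosen primes for which $n_p\geqslant n_0$. The primes of $T$ have distinct residue characteristics, and we shall use this twice. Write
\[
\mf f=\mf m\prod_{\p\in T}\p^{n_p},\qquad
Q=\prod_{\p\in T}p^{n_p},\qquad
\mf Q_1=\prod_{\p\in T}\p^{n_p-e_p},\qquad Q_1=\N\mf Q_1.
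\]
Then $\ord_p(\N\mf m)=e_p$ for $\p\in T$, and
\begin{equation}\label{sizes}
\N\mf f=Q\,\N\mf m,\qquad \N\mf m\ll\N(\mf f+\mf f^*),\qquad Q_1\geqslant Q/\N\mf m.
\end{equation}
For the second relation, note that at each prime the exponent of $\mf m$ is either less than $n_0$ or at most the exponent of $\mf f+\mf f^*$.

Let $m$ be the product of the primes in $\Sigma$, and define
\[
M_0=h\cdot\#(\OK/m^3\OK)^\times,\qquad M=M_0\,\N\mf m,\qquad \nu=\chi^M.
\]
The integer $M_0$ depends only on $K$ and $\Sigma$. Let $R$ be the order of $\nu$.

\begin{lem}\label{orbit}
\begin{enumerate}
\item The character $\nu$ is unramified outside $T$.
\item For every $j\in\Z$, the integer $1+Mj$ is prime to the order of $\chi$. Thus $\chi\nu^j$ is a Galois conjugate of $\chi$, and it has conductor $\mf f$.
\item Let $\p\in T$ and $x\in\Z_p^\times$. Then $\nu_\p(x)$ is a root of unity of $p$-power order, and $\nu_\p(x)=1$ if and only if $x^{M_0}\equiv 1\bmod p^{n_p-e_p}$.
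\end{enumerate}
\end{lem}

\begin{proof}
The order of $(\OK/\mf m)^\times$ divides $\N\mf m\prod_{\mf q\mid m}(\N\mf q-1)$, which divides $M$. This proves (1). The order of $\chi$ divides $h\cdot\#(\OK/\mf f)^\times$, and every prime factor of this number divides $M_0$. This proves (2).

For (3), note that $x^{M_0}\in 1+p^2\Z_p$. The group $(1+p^2\Z_p)/(1+p^{n_p}\Z_p)$ is a non-trivial cyclic $p$-group, also when $p=2$. Since $\chi_\p$ has conductor $p^{n_p}$, it is non-trivial on the subgroup of order $p$, and so it is injective on this group. Hence $\nu_\p(x)=\chi_\p(x^M)$ has $p$-power order, and it equals $1$ precisely when $x^M\equiv1\bmod p^{n_p}$. Finally, $\ord_p(x^M-1)=\ord_p(x^{M_0}-1)+e_p$.
\end{proof}

Each group $(\Z/p^k\Z)^\times$ is cyclic, or the product of a cyclic group and a group of order $2$. Therefore (3) has the following consequence:
\begin{equation}\label{fibre}
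\begin{gathered}
\text{each fibre of $\nu_\p$ on $\Z_p^\times$ is contained in}\\
\text{at most $2M_0$ residue classes modulo $p^{n_p-e_p}$.}
\end{gathered}
\end{equation}

We regard $\nu$ as a character on the ideals prime to $T$, and extend it by zero to the other integral ideals. By Lemma \ref{orbit}, (L2) and (L3), we have for every $j$
\begin{equation}\label{coeff}
a_{\chi\nu^j}(\mf a)=a_\chi(\mf a)\nu(\mf a)^j \quad\text{($\mf a$ prime to $T$)},\qquad C_{\chi\nu^j}=C_\chi,
\end{equation}
and $a_{\chi\nu^j}(\mf a)=0$ if $\mf a$ is not prime to $T$. Moreover, (L1) and (L3) give
\begin{equation}\label{cond}
Q^2\leqslant C_\chi\ll \N\mf n\,\N\mf m^2\,Q^2.
\end{equation}

\subsection{The Average of the Root Numbers}

\begin{lem}\label{gauss}
Let $\p\in T$. There are complex numbers $c_\p(\zeta)\ll p^{e_p-n_p/2}$, indexed by the roots of unity $\zeta\in\nu_\p(\Z_p^\times)$, such that for every $j\in\Z$
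\[
g(\chi_\p\nu_\p^j)^2=\sum_\zeta c_\p(\zeta)\zeta^j.
\]
\end{lem}

\begin{proof}
Write $n=n_p$, and let $c$ and $x$ run over $(\Z/p^n\Z)^\times$. Multiplying out the square gives
\[
g(\chi_\p\nu_\p^j)^2=p^{-n}\sum_c\overline{\chi_\p}(c)\,\overline{\nu_\p}(c)^j\,S(c),\qquad
S(c)=\sum_x e^{2\pi i(x+cx^{-1})/p^n}.
\]
Put $k=\lceil n/2\rceil$. Replacing $x$ by $x(1+p^kz)$ changes $x+cx^{-1}$ by $p^kz(x-cx^{-1})$ modulo $p^n$. On averaging over $z$, only the terms with $x^2\equiv c\bmod p^{n-k}$ remain. There are at most $4p^k$ of these, so $S(c)\ll p^{n/2}$. Now collect the terms with $\overline{\nu_\p}(c)=\zeta$. By \eqref{fibre} there are at most $2M_0p^{e_p}$ of them, and the lemma follows.
\end{proof}

\begin{prop}\label{root}
For every ideal $\mf a$ prime to $T$, we have
\[
\frac1R\sum_{j=0}^{R-1}W(\chi\nu^j)\,\overline{\nu(\mf a)}^{\,j}\ll \N\mf m\cdot Q^{-1/2}.
\]
\end{prop}

\begin{proof}
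Apply (L3) at the primes of $T$ and (L2) at the other finite primes. The archimedean root number does not depend on $j$. We obtain
\[
W(\chi\nu^j)\,\overline{\nu(\mf a)}^{\,j}=W_0\,\xi^j\prod_{\p\in T}g(\chi_\p\nu_\p^j)^2,
\]
where $W_0$ and $\xi$ are independent of $j$, $|W_0|=1$, and $\xi$ is a product of values of $\nu$. In particular $\xi^R=1$. By Lemma \ref{gauss}, the average over $j$ is $W_0$ times the sum of $\prod_{\p}c_\p(\zeta_\p)$ over the tuples $(\zeta_\p)$ with $\xi\prod_\p\zeta_\p=1$. Each $\zeta_\p$ has order a power of the residue characteristic of $\p$, and these characteristics are distinct. Hence there is at most one such tuple. Since $\prod_{\p\in T}p^{e_p}\leqslant\N\mf m$, the proposition follows.
\end{proof}

\subsection{The Ideals in the Kernel of $\nu$}

Let $\mathcal A$ be the set of integral ideals $\mf a\neq\OK$ which are prime to $T$ and satisfy $\nu(\mf a)=1$.

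\begin{prop}\label{count}
\begin{enumerate}
\item For $x\geqslant1$, the number of $\mf a\in\mathcal A$ with $\N\mf a\leqslant x$ is $O(1+x/Q_1)$.
\item Every $\mf a\in\mathcal A$ satisfies $\N\mf a\geqslant (Q_1/4)^{1/(hM_0)}$.
\end{enumerate}
\end{prop}

\begin{proof}
The character $\nu$ is trivial on $K^\times$ and at the infinite place, and it is unramified outside $T$. Thus, for $\alpha\in K^\times$ prime to $T$,
\[
\nu(\alpha\OK)=\prod_{\p\in T}\nu_\p(\alpha)^{-1}.
\]
The factors on the right have orders which are powers of distinct primes. Therefore $\nu(\alpha\OK)$ determines every $\nu_\p(\alpha)$.

To prove (1), fix integral ideals $\mf b$ prime to $m$ representing the ideal classes. An ideal $\mf a\in\mathcal A$ of norm at most $x$ has the form $\alpha\mf b^{-1}$, where $\alpha\in\mf b$, $|\alpha|^2\leqslant x\N\mf b$ and $\nu(\alpha\OK)=\nu(\mf b)$. By \eqref{fibre}, such elements $\alpha$ lie in $O(1)$ cosets of the lattice $\mf b\mf Q_1\subset\C$. Two distinct points of one coset are at distance at least $(Q_1\N\mf b)^{1/2}$. Comparing areas of discs, we see that each coset contributes $O(1+x/Q_1)$ points.

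To prove (2), write $\mf a^h=\alpha\OK$. Then $\nu_\p(\alpha)=1$ for every $\p\in T$, so $\alpha^{M_0}\equiv 1\bmod\mf Q_1$ by Lemma \ref{orbit}(3). Since $\alpha$ is not a unit, $\alpha^{M_0}\ne1$. Hence
\[
Q_1\leqslant|\alpha^{M_0}-1|^2\leqslant 4|\alpha|^{2M_0}=4\,\N\mf a^{hM_0}.\qedhere
\]
\end{proof}

\section{Proof of the Non-vanishing Theorem}\label{s4}

We keep the notation of Section \ref{s3}, and put $B=\N\mf n\,\N\mf m^6$ and $\delta=1/(4hM_0)$.

\begin{prop}\label{moment}
For $0<\varepsilon\leqslant1/4$, we have
\[
\frac1R\sum_{j=0}^{R-1}L(E/K,\chi\nu^j,1)
=1+O\left(Q_1^{-\delta}+(B/Q)^{1/4}(BQ^2)^{\varepsilon}\right).
\]
\end{prop}

\begin{proof}
Take $X=(C_\chi Q)^{1/2}$ and $Y=(C_\chi/Q)^{1/2}$. By \eqref{cond}, we have $Q\leqslant X\leqslant C_\chi$ and $1\leqslant Y\leqslant C_\chi$. By \eqref{coeff}, Lemma \ref{afe} applies to every $\chi\nu^j$ with these same values of $X$ and $Y$. We average its two sums separately, using the bound $a_\chi(\mf a)\ll\N\mf a^{1/2+\varepsilon}$.

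The average of the first sum is
\[
V(1/X)+\sum_{\mf a\in\mathcal A}\frac{a_\chi(\mf a)}{\N\mf a}V\Big(\frac{\N\mf a}{X}\Big).
\]
By \eqref{V}, we have $V(1/X)=1+O(Q^{-1/2})=1+O(Q_1^{-\delta})$. Put $x_0=(Q_1/4)^{1/(hM_0)}$. Splitting into dyadic ranges and using Proposition \ref{count}, we find that the sum over $\mathcal A$ is
\[
\ll\sum_{\substack{i\geqslant0\\ 2^i\geqslant x_0}}2^{i(\varepsilon-1/2)}\Big(1+\frac{2^i}{Q_1}\Big)\Big(1+\frac{2^i}{X}\Big)^{-2}
\ll Q_1^{-\delta}+\frac{X^{1/2+\varepsilon}}{Q_1}.
\]
By Proposition \ref{root}, the average of the second sum, including the root number, is
\[
\ll \N\mf m\,Q^{-1/2}\sum_{\mf a}\N\mf a^{\varepsilon-1/2}\Big(1+\frac{\N\mf a}{Y}\Big)^{-2}
\ll \N\mf m\,Q^{-1/2}\,Y^{1/2+\varepsilon}.
\]
Since $Q_1\geqslant Q/\N\mf m$, this quantity and $X^{1/2+\varepsilon}/Q_1$ are both at most $\N\mf m\,Q^{-3/4}C_\chi^{1/4+\varepsilon}$. By \eqref{cond}, the last expression is $O((B/Q)^{1/4}(BQ^2)^\varepsilon)$.
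\end{proof}

\begin{thm}\label{nv}
For every $\eta>0$ there is a constant $C\geqslant1$, depending only on $K$, $\Sigma$, $n_0$ and $\eta$, with the following property. If $\chi$ has finite order, is unramified outside $\Sigma$ and satisfies $L(E/K,\chi,1)=0$, then its conductor satisfies
\begin{equation}\label{ineq}
\N\mf f\leqslant C\left(\N\mf n\cdot\N(\mf f+\mf f^*)^7\right)^{1+\eta}.
\end{equation}
\end{thm}

\begin{proof}
By (L4) and Lemma \ref{orbit}(2), the left hand side in Proposition \ref{moment} is zero. Suppose that $Q\geqslant B^{1+\eta}$, and take $\varepsilon=\eta/(16(1+\eta))$. Then
\[
(B/Q)^{1/4}\leqslant Q^{-4\varepsilon},\qquad (BQ^2)^\varepsilon\leqslant Q^{3\varepsilon},\qquad Q_1\geqslant Q/\N\mf m\geqslant Q^{5/6}.
\]
The proposition now gives $1\ll Q^{-5\delta/6}+Q^{-\varepsilon}$, so that $Q\ll1$. Thus $Q\ll B^{1+\eta}$ in every case. By \eqref{sizes}, we conclude that
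\[
\N\mf f=Q\,\N\mf m\ll(\N\mf n\,\N\mf m^7)^{1+\eta}\ll\left(\N\mf n\cdot\N(\mf f+\mf f^*)^7\right)^{1+\eta}.\qedhere
\]
\end{proof}

\begin{cor}\label{finite}
Let $\KK/K$ be one-sided and unramified outside $\Sigma$. Then only finitely many characters of $\Gal(\KK/K)$ of finite order satisfy \eqref{ineq}. In particular, the order of vanishing of $L(E/F,s)$ at $s=1$ is bounded as $F$ runs over the finite extensions of $K$ in $\KK$.
\end{cor}

\begin{proof}
At a prime whose inertia group in $\Gal(\KK/K)$ is finite, the conductor exponents of these characters are bounded. For every $\mf q$, at least one of $\mf q$ and $\mf q^*$ is such a prime. Hence $\N(\mf f+\mf f^*)$ is bounded, and \eqref{ineq} bounds $\N\mf f$. There are only finitely many characters of finite order with bounded conductor. The last assertion follows because $L(E/F,s)$ is the product of the $L(E/K,\chi,s)$ over the characters $\chi$ of $\Gal(F/K)$.
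\end{proof}

\section{Proof of the Finite Generation Theorem}\label{s5}

We use the following result of Bertolini, Darmon and Rotger \cite[Theorem A]{BDR}. For a refinement concerning Selmer groups, see Kings, Loeffler and Zerbes \cite[Theorem 11.7.4]{KLZ}.

\begin{thm}[Bertolini--Darmon--Rotger]\label{bdr}
Let $E/\Q$ be an elliptic curve without complex multiplication. Let $\rho$ be an odd, irreducible, two-dimensional Artin representation of $\Gal(\overline\Q/\Q)$ whose conductor is prime to that of $E$. If $L(E,\rho,1)\neq0$, then $\rho$ does not occur in $E(\overline\Q)\otimes\C$.
\end{thm}

For the rest of the paper, $E/\Q$ is an elliptic curve of conductor $N$ without complex multiplication. By the modularity theorem and quadratic base change, the preceding sections apply to $E/K$.

\begin{prop}\label{parts}
Assume that $N$ is prime to $D$ and to the primes in $\Sigma$. Let $\chi$ be a character of $\Gal(\overline\Q/K)$ of finite order, unramified outside $\Sigma$. If $\chi$ occurs in $E(\overline\Q)\otimes\C$, then its conductor satisfies \eqref{ineq}.
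\end{prop}

\begin{proof}
Suppose that \eqref{ineq} fails. Since $C\geqslant1$, we have $\mf f\neq\mf f^*$. Thus $\chi$ differs from its conjugate under $\Gal(K/\Q)$, and $\rho=\Ind_K^\Q\chi$ is irreducible. It is odd because $K$ is imaginary, and its conductor $|D|\,\N\mf f$ is prime to $N$. By Theorem \ref{nv},
\[
L(E,\rho,1)=L(E/K,\chi,1)\neq0.
\]
The same argument applies to $\overline\chi$, so the normalisation of the reciprocity map plays no role. Theorem \ref{bdr} and Frobenius reciprocity now give
\[
\Hom_{\Gal(\overline\Q/K)}(\chi,E(\overline\Q)\otimes\C)=\Hom_{\Gal(\overline\Q/\Q)}(\rho,E(\overline\Q)\otimes\C)=0.\qedhere
\]
\end{proof}

\begin{thm}\label{fg}
Let $\KK/K$ be one-sided, and assume that no prime dividing $N$ ramifies in $\KK/\Q$. Then $E(\KK)$ is finitely generated.
\end{thm}

\begin{proof}
Let $\Sigma$ be the set of primes which ramify in $\KK/\Q$. By Corollary \ref{finite} and Proposition \ref{parts}, only finitely many characters of $\Gal(\KK/K)$ occur in $E(\KK)\otimes\C$. Let $F$ be the finite extension of $K$ which they cut out. Since $E(\KK)\otimes\C$ is the direct sum of its character eigenspaces, $\Gal(\KK/F)$ acts trivially on it.

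By Serre's theorem \cite{Se}, the image of $\Gal(\overline\Q/K)$ acting on the torsion of $E$ is open in $\mathrm{GL}_2(\widehat\Z)$. The closure of its commutator subgroup is therefore open in $\mathrm{SL}_2(\widehat\Z)$. This subgroup fixes the torsion points of $E(\KK)$, because $\KK/K$ is abelian. Hence the torsion subgroup of $E(\KK)$ is finite, say of order $t$.

If $P\in E(\KK)$ and $\sigma\in\Gal(\KK/F)$, then $\sigma P-P$ is a torsion point of $E(\KK)$, and so $tP\in E(F)$. Thus multiplication by $t$ maps $E(\KK)$ into the finitely generated group $E(F)$ with finite kernel. This completes the proof.
\end{proof}

We end with a case of Mordell's conjecture over these infinite extensions. It applies, for example, to the modular curve $X_0(N)$ when its genus is at least $2$.

\begin{cor}
Let $E$ and $\KK$ be as in Theorem \ref{fg}. Let $Z/K$ be a smooth projective curve of genus at least $2$ with a non-constant morphism $\phi\colon Z\to E$ over $K$. Then $Z(\KK)$ is finite.
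\end{cor}

\begin{proof}
By Theorem \ref{fg}, we have $E(\KK)=E(F)$ for some finite extension $F$ of $K$ in $\KK$. Every point of $Z(\KK)$ therefore has degree at most $\deg\phi$ over $F$. By class field theory $\Gal(\KK/F)$ is topologically finitely generated, so it has only finitely many open subgroups of index at most $\deg\phi$. Hence all points of $Z(\KK)$ are defined over a single number field, and Faltings' theorem applies.
\end{proof}

\begin{thebibliography}{GHKL}

\bibitem[BDR]{BDR} M. Bertolini, H. Darmon and V. Rotger, \emph{Beilinson--Flach elements and Euler systems II: the Birch--Swinnerton-Dyer conjecture for Hasse--Weil--Artin $L$-series}, J. Algebraic Geom. 24 (2015), 569--604.

\bibitem[CKL]{CKL} J. Choi, Y. Kezuka and Y. Li, \emph{Analogues of Iwasawa's $\mu=0$ conjecture and the weak Leopoldt conjecture for a non-cyclotomic $\Z_2$-extension}, arXiv:1711.01697.

\bibitem[GHKL]{GHKL} R. Gajek-Leonard, J. Hatley, D. Kundu and A. Lei, \emph{On a conjecture of Mazur predicting the growth of Mordell--Weil ranks in $\Z_p$-extensions}, preprint.

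\bibitem[Hi]{Hi} H. Hida, \emph{On the critical values of $L$-functions of $\mathrm{GL}(2)$ and $\mathrm{GL}(2)\times\mathrm{GL}(2)$}, Duke Math. J. 74 (1994), 431--529.

\bibitem[JL]{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004), 117--290.

\bibitem[Ke]{Ke} Y. Kezuka, \emph{On the main conjecture of Iwasawa theory for certain non-cyclotomic $\Z_p$-extensions}, arXiv preprint, November 2017.

\bibitem[KL]{KL} D. Kundu and A. Lei, \emph{Mazur's growth number conjecture in the rank one case}, preprint.

\bibitem[KLZ]{KLZ} G. Kings, D. Loeffler and S. L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Cambridge J. Math. 5 (2017), 1--122.

\bibitem[KS]{KS} J. Kwon and H.-S. Sun, \emph{Non-vanishing of special $L$-values of cusp forms on $\mathrm{GL}(2)$ with totally split prime power twists}, preprint.

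\bibitem[Ma]{Ma} B. Mazur, \emph{Modular curves and arithmetic}, Proc. Internat. Congress of Mathematicians (Warsaw, 1983), 185--211.

\bibitem[Mu]{Mu} K. M\"uller, \emph{The main conjecture for imaginary quadratic fields for the split prime $p=2$}, arXiv:2002.05647.

\bibitem[OAI]{OAI} OpenAI, \emph{Modularity of elliptic curves over imaginary quadratic fields}, preprint, October 2026.

\bibitem[Ro]{Ro} D. E. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984), 409--423.

\bibitem[Se]{Se} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.

\end{thebibliography}

\end{document}
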